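\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\bP{\mathbb P}
\newcommand\bT{\mathbb T}
\newcommand\TT{\mathbf T}
\newcommand\cF{\mathcal F}
\newcommand\cS{\mathcal S}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hill{\operatorname{Hill}}

\title{Graph potentials and topological quantum field theories\\ in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge2$ we attach Laurent polynomials to colored trivalent graphs; for $n=2$ they are the graph potentials of Belmans--Galkin--Mukhopadhyay. We prove that they define a topological quantum field theory, whose Frobenius algebras are generated by the Hamiltonians of the periodic Toda chain, and we obtain a Verlinde formula for their periods. We then show that these periods are the quantum periods of the moduli spaces of stable bundles of rank $n$ on a curve, with fixed determinant of degree coprime to $n$.
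\end{abstract}

\tableofcontents

\section{Introduction}
Belmans, Galkin and Mukhopadhyay built a two-dimensional topological quantum field theory (TQFT) out of Laurent polynomials indexed by trivalent graphs \cite{BGM1}. In \cite{BGM2} they identified its partition function with the quantum period of the moduli space of rank~2 bundles of odd degree on a curve. Both results rest on the function $abc+a/bc+b/ac+c/ab$, and \cite[\S1.1]{BGM1} asks for further functions of this kind and for their geometric meaning.

Our main result is a graph potential field theory in \emph{every} rank. We also compute this theory explicitly and identify its partition function with a quantum period.

\subsection{Graph potentials}
Fix $n\ge2$. Let $\bT=\{a\in(\bC^\times)^n: a_1\cdots a_n=1\}$, with indices modulo $n$, and put $(\tau a)_i=a_{i+1}$ and $a_i^*=1/a_{1-i}$. The characters $a^\lambda$ of $\bT$ are indexed by
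\[P=\Big\{\lambda\in\mathbb Q^n:\ \sum\lambda_i=0,\ \lambda_i-\lambda_j\in\bZ\Big\}.\]
We write $[f]_a$ for the constant term of $f$ in the variables $a$.

\paragraph{The vertex potential}
In Section~\ref{s:def} we define a Laurent polynomial $Y(a,b,c;w)$ with nonnegative integer coefficients. Here $a,b,c\in\bT$, and $w$ consists of $\binom{n-1}2$ auxiliary variables. For $n=2$, in the coordinates $a_2,b_2,c_2$, it is the function displayed above.

\paragraph{The construction for a graph}
Let $\gamma$ be a connected trivalent graph of genus $g$, possibly with leaves. Order the half-edges at each vertex, and give each internal edge $e$ a color $d_e\in\bZ/n$. The \emph{degree} of $\gamma$ is $d=\sum d_e$. Attach a variable in $\bT$ to each half-edge. The variables $a,a'$ on the two halves of $e$ are related by $a_ia'_j=1$ for $i+j\equiv1-d_e$. We set
\[W_\gamma=\sum_{v}Y\big(a^{v,1},a^{v,2},(a^{v,3})^*;w^v\big),\qquad Z_\gamma=[\exp(tW_\gamma)]_{\mathrm{int}},\]
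where the constant term is taken in all variables except those on the leaves. Without leaves, $W_\gamma$ has $(n^2-1)(g-1)$ variables and $Z_\gamma=\sum_k[W_\gamma^k]t^k/k!$ encodes its period sequence. For $n=2$ a colored edge plays the role of a colored vertex in \cite{BGM1}.

\subsection{Overview of the results}
\paragraph{An elementary transformation}
Put $B(a,b)=\sum_i(a_i/b_i+b_i/a_{i+1})$.

\begin{alphatheorem}\label{A}
For general $a,a',c\in\bT$ and $z\in\bC^\times$ there is a birational automorphism $(b,w)\mapsto(b',w')$ of $\bT\times(\bC^\times)^{\binom{n-1}2}$, preserving the logarithmic volume form up to sign, such that
\[Y(a,b,c;w)+B(za',b)=Y(a',b',c;w')+B(za,b').\]
\end{alphatheorem}
For $n=2$ the function $B(za,b)$ is itself a vertex potential, and this is the mutation of \cite[Theorem~A]{BGM1}.

\paragraph{The field theory}
The next theorem extends \cite[Theorem~B]{BGM1} from $n=2$ to all $n$. Let $\bT_{\mathrm c}\subset\bT$ be the compact torus.

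\begin{alphatheorem}\label{B}
The function $Z_\gamma$ is symmetric in the leaf variables and depends only on the genus, the degree and the number of leaves of $\gamma$. For every $t\in\bC$ the $Z_\gamma$ of degree $0$ define a TQFT with state space $L^2(\bT_{\mathrm c})$, on the bordisms whose components are identity cylinders or have negative Euler characteristic.

Over $\bC((t))$ this theory is the direct sum of the TQFTs of commutative Frobenius algebras $A_o$, indexed by the $S_n$-orbits $o\subset P$. The algebra $A_o$ has dimension $|o|$ and is generated by the Hamiltonians of the periodic Toda chain with $n$ particles.
\end{alphatheorem}

\paragraph{The partition function}
The Toda Hamiltonians are the coefficients of a polynomial $\TT(u)$, recalled in \eqref{e:toda}. To a polynomial $T(u)=u^n+\sum_{k\le n-2}E_ku^k$ one associates its Hill determinant $\Hill_T(u)$, recalled in \eqref{e:hill}. The rotation $\tau$ defines an element of $A_o$.

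\begin{alphatheorem}\label{C}
For $\lambda\in o$, the handle element of $A_o$ is
\[J=\det\Big(\frac1{j!}\,\partial_u^j\,\partial_{E_k}\Hill_T(u)\Big)_{0\le j,k\le n-2}\Big|_{T=\TT,\ u=-\lambda_1}.\]
Hence $Z_\gamma=\sum_o\tr_{A_o}(J^{g-1}\tau^d)$ if $\gamma$ has no leaves.
\end{alphatheorem}

\paragraph{Mirror symmetry}
Let $C$ be a smooth projective complex curve of genus $g\ge2$. Let $N$ be the moduli space of stable bundles on $C$ of rank $n$, with fixed determinant of degree $d$ coprime to $n$. It is a Fano manifold with $\operatorname{Pic}N=\bZ\Theta$ and $-K_N=2\Theta$. Its \emph{quantum period} is
\[G_N(t)=1+\sum_{k\ge1}t^{2k}\int_{[\overline M_{0,1}(N,k)]^{\mathrm{vir}}}\psi^{2k-2}\operatorname{ev}^*[\mathrm{pt}].\]

\begin{alphatheorem}\label{D}
If $\gamma$ has genus $g$, degree $d$ and no leaves, then $Z_\gamma=G_N$. Thus $W_\gamma$, which has $\dim N$ variables, is a mirror partner of $N$.
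\end{alphatheorem}
The case $n=2$ is the mirror theorem of \cite{BGM2}.

One rank~2 statement is not extended here. For $n\ge3$ we prove that the potentials of different graphs have equal periods, but we do not prove that they are related by birational changes of coordinates.

\subsection{Comparison to earlier work}
The closest work in higher rank is Fei's \cite{Fei}. He identifies the mirror of the three-point conformal block variety of $\mathrm{SL}_n$ with the product of a torus and an open part of the half-spin cone. On it he finds $2n$ boundary theta functions, each a spinor coordinate times a monomial. Their tropicalizations give polytopes for the fusion rules, which he glues along trivalent graphs. The $2n$ summands of $Y$ have this shape and we expect them to be his functions, so we claim no priority for the vertex potential itself. Theorems~\ref{A}--\ref{D} concern the Laurent polynomials rather than their tropicalizations, and their proofs do not use \cite{Fei}. The analogous potentials for tensor products are due to Goncharov--Shen \cite{GS}.

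Kontsevich--Odesskii \cite{KO} also found the rank~2 kernel, and posed the problem of finding multiplication kernels for quantum integrable systems. Theorem~\ref{B} gives one for the periodic Toda chain, with associativity as an identity of integrals.

We take the $Q$-operator from Pasquier--Gaudin \cite{PG}, separation of variables from Gutzwiller, Sklyanin and Kharchev--Lebedev \cite{Gu,Sk,KL}, and the Whittaker integral from Givental \cite{Gi2}. Characterizing a kernel by a wave equation and an initial condition is the method of Delsarte and Levitan. Formulas of the type in Theorem~\ref{C}, and the appearance of Baxter's equation in Section~\ref{s:app}, are expected from gauge theory \cite{NS,Po}. That section also adapts arguments of Braverman \cite{Br}, Marian--Oprea \cite{MO} and Schimpf \cite{Sc}; see \cite{Ne,OSX} for related work.

\section{Graph potentials}
\subsection{Definition}\label{s:def}
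We write $Ii$ for $I\cup\{i\}$. The \emph{cube recurrence} for nonzero numbers $(x_I)_{I\subset[1,n]}$ is
\begin{equation}\label{e:cube}
x_{Ij}x_{Iik}=x_Ix_{Iijk}+x_{Ii}x_{Ijk}+x_{Ik}x_{Iij}\qquad(i<j<k\text{ not in }I).
\end{equation}
By Henriques--Speyer \cite[Theorem~1 and \S2]{HS} its solutions form an irreducible variety $\cS_n$. Birational coordinates on it are the $x_I$ with $I$ an interval, possibly empty.

The intervals are the vertices of a tiling of a $2n$-gon by the rhombi $(I,Ii,Iij,Ij)$, $I=[i+1,j-1]$. Its boundary vertices are $I_k=[1,k]$ and $I_{n+k}=[k+1,n]$ for $0\le k\le n$, with indices in $\bZ/2n$. Let $I_k'$ be the fourth vertex of the square of the $n$-cube through $I_{k-1},I_k,I_{k+1}$, and put
\[\vartheta_k=x_{I_k'}/x_{I_k},\qquad e_k=x_{I_k}/x_{I_{k-1}}.\]

\begin{definition}
For $x\in\cS_n$ and $\xi\in(\bC^\times)^{\bZ/2n}$ we set
\[Y=\sum_{k\in\bZ/2n}\frac{\xi_k}{\xi_{k+1}}\vartheta_k,\qquad y_k=\frac{\xi_k}{e_k},\qquad a_i=y_{2i-1},\quad b_i=y_{2i},\quad c_i=\xi_i\xi_{i+n}.\]
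\end{definition}

These functions are invariant under rescaling $x$, and under $(x_I,\xi_i,\xi_{i+n})\mapsto(x_I\prod_{j\in I}\theta_j,\theta_i\xi_i,\xi_{i+n}/\theta_i)$. We normalize $x_\emptyset=1$, $\xi_i=c_i$ and $\xi_{i+n}=1$ for $1\le i\le n$. The $x_{I_k}$ are then monomials in $a,b,c$, and $w$ denotes the remaining interval coordinates. This defines $Y(a,b,c;w)$ whenever $\prod a_ib_i=\prod c_i$. Rescaling the $x_I$ with $|I|$ odd shows that
\begin{equation}\label{e:parity}
Y(sa,s^{-1}b,c;w)\text{ and }Y(a,b,c;w)\text{ differ by a rescaling of }w.
\end{equation}

To make $Y$ explicit, put $X_{ij}=x_{[i+1,j]}$ and
\[f_{ij}=c_j\frac{X_{i,j-1}}{X_{ij}}\quad(0\le i<j\le n),\qquad h_{ij}=\frac{X_{i-1,j}}{X_{ij}}\quad(1\le i\le j\le n).\]
Then $f_{0j}=y_j$, $h_{in}=y_{n+i}$ and $c_j=f_{j-1,j}h_{jj}$. Giving $(a,b,c,w)$ is the same as giving the $f_{ij},h_{ij}$ subject to
\begin{equation}\label{e:flat}
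u_{ij}:=f_{ij}/h_{ij}=f_{i-1,j}/h_{i,j-1}\qquad(1\le i<j\le n).
\end{equation}

\begin{lemma}
Define $\phi_{1j}=h_{1j}$, $\phi_{ii}=h_{11}$ and
\[\phi_{ij}=\phi_{i-1,j-1}+\frac{f_{ij}}{f_{i-1,j}}(\phi_{i-1,j}+\phi_{i,j-1})\qquad(2\le i<j\le n).\]
Then, summing over all defined terms,
\begin{equation}\label{e:Y}
Y=u_{1n}+\sum\frac{f_{i+1,j}}{f_{i,j+1}}+\sum\frac{h_{i,j+1}}{h_{i+1,j}}+\sum\frac{f_{ij}}{f_{i+1,j+1}}+\sum\frac{h_{ij}}{h_{i+1,j+1}}+\frac{c_n\phi_{n-1,n}}{c_1f_{n-1,n}}.
\end{equation}
In particular $Y$ is a Laurent polynomial with nonnegative integer coefficients.
\end{lemma}
\begin{proof}
Let $0<k<n$. Apply \eqref{e:cube} to $I=[i+2,k-1]$ and the indices $i+1<k<k+1$, divide by $X_{ik}X_{i+1,k}$, and sum over $i$. This shows that $(c_k/c_{k+1})\vartheta_k$ is the sum of the terms with $j=k$ in the first and third sums. Likewise, $I=[k+2,j-1]$ with the indices $k<k+1<j$ shows that $\vartheta_{n+k}$ is the sum of the terms with $i=k$ in the second and fourth sums. Next, $c_n\vartheta_n=u_{1n}$. Finally, $I=[i+1,j-1]$ with the indices $1<i<j$ gives $\phi_{ij}=x_{\{1\}\cup[i+1,j]}/X_{ij}$, so the last term is $\vartheta_0/c_1$.
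\end{proof}

Let $Y_+$ consist of $u_{1n}$, the first two sums in \eqref{e:Y}, and the terms with $i+j$ even in the other two sums. Put $\delta_s=0$ for odd $s$ and $\delta_s=n+1-s$ for even $s$, and set
\[\deg f_{ij}=\delta_{i+j}+i,\qquad \deg h_{ij}=\delta_{i+j}+j-n.\]
This grading respects \eqref{e:flat}, and gives $\deg a_i=\deg c_i=0$ and $\deg b_i=n+1-2i$.

\begin{lemma}\label{l:lead}
\begin{enumerate}
\item The monomials of $Y_+$ have degree $1$, and those of $Y-Y_+$ have negative degree.
\item $Y_+$ is invariant under an action of $\bT$ that lifts $(a,b,c)\mapsto(\theta a,b,\theta c)$.
\item For $i<n$, the ratio $b_i/b_{i+1}$ is a product of two monomials of $Y_+$.
\item If all monomials of $Y_+$ equal $1$, then $f_{ij}=h_{ij}=y_{i+j}$, and so $c=ab$. The same holds at a positive real point with $b=1$ at which all these monomials are at most $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
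(1) Only the last term of \eqref{e:Y} needs an argument. Put $s=i+j$. The degree of $f_{ij}/f_{i-1,j}$ is $n+2-s$ for even $s$ and $s-n-1$ for odd $s$. By induction, the monomials of $\phi_{ij}$ have degree at most $0$ for even $s$ and at most $s-n-1$ for odd $s$. Now use $\deg f_{n-1,n}=n-1$.

(2) Multiply $f_{ij}$ and $h_{ij}$ by $\theta_k$ when $i+j=2k-1$.

(3) For even $s$, write $y_s/y_{s+2}$ as $(y_s/z)(z/y_{s+2})$, with $z=f_{1,s+1}$ if $s<n$ and $z=h_{s-n+1,n-1}$ if $s\ge n$.

(4) The terms of the first two sums are the ratios $u_{i,j-1}/u_{ij}$ and $u_{ij}/u_{i-1,j}$. So in the first case all $u_{ij}$ equal $1$. In the second case these terms give $u_{ij}\le u_{1n}\le1$. The other terms give $f_{ij}\ge1\ge h_{ij}$ for even $i+j$, so $u_{ij}\ge1$ by \eqref{e:flat}. Once all $u_{ij}$ equal $1$, the claim follows from \eqref{e:flat}.
\end{proof}

\subsection{Elementary transformations}
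Consider $\cS_{n+1}$ with index set $[0,n]$. Its points give two points of $\cS_n$, namely $x_I$ and $x_I'=(-1)^{\binom{|I|}2}x_{I\cup\{0\}}$. With $r=x'/x$, equation \eqref{e:cube} for $0<i<j$ becomes
\begin{equation}\label{e:CR}
x_{Ii}x_{Ij}(r_{Ij}-r_{Ii})=(-1)^{|I|}x_Ix_{Iij}(r_I-r_{Iij}).
\end{equation}
This relation is linear in $x'$ and unchanged by $x\leftrightarrow x'$. Let $\omega(x)$ be the logarithmic volume form in the interval coordinates.

\begin{lemma}\label{l:strip}
Both $(x,x'_{I_0},\dots,x'_{I_n})$ and $(x',x_{I_n},\dots,x_{I_{2n}})$ are birational coordinates on $\cS_{n+1}$, and
\[\omega(x)\wedge\bigwedge_{k=0}^n\dlog x'_{I_k}=\pm\,\omega(x')\wedge\bigwedge_{k=n}^{2n}\dlog x_{I_k}.\]
\end{lemma}
\begin{proof}
Up to signs, the first system consists of the interval coordinates. Move the path $I_0,\dots,I_n$ across the tiling, one rhombus at a time, until it is $I_{2n},\dots,I_n$. Each move replaces the coordinate $x_{Ii}$ by $x'_{Ij}$. By \eqref{e:cube}, their product is a function of the other coordinates.
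\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
\emph{The identity.} Apply \eqref{e:CR} to the square through $I_{k-1},I_k,I_{k+1}$. In each of the cases $k=0$, $0<k<n$, $k=n$ and $n<k<2n$ it reads
\[\vartheta_k'-\vartheta_k=(-1)^k\big(e'_{k+1}/e_k-e_{k+1}/e'_k\big).\]
Use the same $\xi$ for $x$ and $x'$, multiply by $\xi_k/\xi_{k+1}$ and sum over $k$. We obtain
\[Y(a',b',c;w')-Y(a,b,c;w)=B(a',b)-B(a,b'),\qquad a,a'\in(\bC^\times)^n.\]

\emph{Birationality.} For fixed general $x$, the possible $x'$ form an open part of an $(n+1)$-dimensional vector space, defined by \eqref{e:CR} on the rhombi. The $e'_k$ with $k$ odd are $n$ ratios of linear forms on it. They are birational coordinates on its projectivization as soon as their Jacobian is nonzero.

We check this at $x'=x$, with $x$ positive. Let $r$ be a real solution of \eqref{e:CR} with $r_{I_{2i}}=r_{I_{2i+1}}=:z_i$ for all $i$. We must show that $r$ is constant. Give an oriented edge $p\to q$ the value $(-1)^{|p|}r_pr_q$. The sum around the rhombus $(I,Ii,Iij,Ij)$ is
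\[(-1)^{|I|}(r_I-r_{Iij})(r_{Ii}-r_{Ij}),\]
which is at most $0$ by \eqref{e:CR}. The sum around the boundary is $\frac12\sum(z_i-z_{i+1})^2$. So all $z_i$ are equal, and $r$ is constant.

Thus $(x,x'_\emptyset,e'_{\mathrm{odd}})$ are birational coordinates, and by symmetry so are $(x',x_\emptyset,e_{\mathrm{odd}})$.

\emph{Volume forms.} At a general point, let $F$ and $F'$ be the tangent spaces to the loci where $x$, respectively $x'$, is fixed, taken modulo rescaling. Describe their elements by the variations $\varphi$ of $\log x'$, respectively $\varphi'$ of $\log x$.

Then $\varphi\in F$ if and only if $r\varphi$ solves \eqref{e:CR}. This is equivalent to the edge function $r_pr_q(\varphi_q-\varphi_p)$ summing to zero around every rhombus. The same holds for $F'$ with $1/r$ in place of $r$. So the discrete Moutard transformation
\[\varphi'_q-\varphi'_p=r_pr_q(\varphi_q-\varphi_p)\]
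identifies $F$ with $F'$.

On $F$, let $D$, $D_1$ and $D_2$ be the wedge products of the $\dlog e_k'$ over odd $k$, over $1\le k\le n$, and over $n<k\le2n$. Define $D'$ and $D_2'$ on $F'$ in the same way, using the $e_k$. Put $r_1^\times=\prod_{0<k<n}r_{I_k}$ and $r_2^\times=\prod_{n<k<2n}r_{I_k}$. Then
\[D'=r_{I_0}r_{I_n}r_1^\times r_2^\times D,\qquad D_2'=r_{I_0}r_{I_n}(r_2^\times)^2D_2.\]
For fixed $x$, the form $\bigwedge_pdr_p$ along a path is unchanged by the moves in Lemma~\ref{l:strip}, by \eqref{e:CR}. Hence $r_1^\times D_1=\pm r_2^\times D_2$, and so $D'/D_2'=\pm D/D_1$. With Lemma~\ref{l:strip}, this shows that our two coordinate systems have the same logarithmic volume form up to sign.

Now put $x_\emptyset=x'_\emptyset=1$. Fix $e_{\mathrm{odd}}$ and $e'_{\mathrm{odd}}$ so that the two external variables are $sa$ and $s'a'$, with $a,a'\in\bT$ and general $s,s'$ satisfying $ss'=z$. The theorem follows from \eqref{e:parity}.
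\end{proof}

\subsection{Periods}
Suppose that a birational automorphism of a torus preserves the logarithmic volume form up to sign, and carries one Laurent polynomial to another. Then their powers have equal constant terms \cite[\S2.3]{BGM1}. Put
\[K(a,b,c)=[\exp(tY)]_w,\qquad(\Delta f)(a,b)=[K(a,b,c)f(c)]_c.\]

\begin{lemma}\label{l:rot}
We have $K(a,b,c)=K(b,\tau a,\tau c)$.
\end{lemma}
\begin{proof}
Put $\hat x_I=x_{(I+1)\triangle\{1\}}$, with $I+1$ taken modulo $n$, and $\hat\xi_k=\xi_{k+1}$. Then $\hat x$ satisfies \eqref{e:cube}, and $\hat\vartheta_k=\vartheta_{k+1}$ and $\hat y_k=y_{k+1}$. Up to signs, the interval coordinates of $x$ and $\hat x$ are the two systems of Lemma~\ref{l:strip}, for the index set $[1,n]$. Both contain all the boundary values $x_{I_k}$. So the fact just recalled applies to the variables $w$.
\end{proof}

\section{Topological quantum field theories from graph potentials}
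\subsection{The Toda chain}
Let $\cF=\bC[P][[t]]$, with the symmetric form $\langle f,g\rangle=[f(a)g(a^*)]_a$ and the self-adjoint operator $(\tau f)(a)=f(\tau a)$. A \emph{sector} is the part of $\cF$ given by a coset of the root lattice. Put
\[p_ja^\lambda=\lambda_ja^\lambda,\qquad\alpha_i=t^2a_i/a_{i+1},\qquad q=(-1)^nt^{2n}.\]
Call a finite set $S$ \emph{sparse} if $S\cap(S+1)=\emptyset$. The coefficients of
\begin{equation}\label{e:toda}
\TT(u)=\sum_{S\subset\bZ/n\text{ sparse}}\ \prod_{i\in S}\alpha_i\prod_{j\notin S\cup(S+1)}(u+p_j)
\end{equation}
are the Toda Hamiltonians. They commute with each other \cite{Sk} and with $\tau$, and they are self-adjoint.

\paragraph{Blocks}
We also need a deformation. Let $R=\bC[[\epsilon_1,\dots,\epsilon_n]]/(\sum\epsilon_i)$ and $\cF_\epsilon=a^\epsilon R[P][[t]]$. The form pairs $\cF_\epsilon$ with the space for the reversed vector $\epsilon$. Nonintegral powers of $t$ factor out of all formulas below, and we drop them by evaluating exponents of $t$ at $\epsilon=0$.

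Modulo $t$, the operator $\TT(u)$ acts on $a^\sigma$ by $\prod(u+\sigma_i)$. Modulo any power of $t$, each vector generates a finite $R$-module under $\TT$. By Hensel's lemma, $\cF_\epsilon$ is therefore the completed direct sum of \emph{blocks} $M_{o,\epsilon}$, indexed by the $S_n$-orbits $o\subset P$.

Let $\pi_o$ be the projection to $M_{o,\epsilon}$. The vectors $\pi_oa^{\epsilon+\lambda}$, $\lambda\in o$, form a basis of this block over $R[[t]]$. On the block we can substitute $\TT$ into any entire function of $T$, by Taylor expansion at $\prod(u+\lambda_i)$. We write $U_o=\bZ-\lambda_1$, and we omit $\epsilon$ when it is zero. Different blocks $M_o$ are orthogonal, and the form is perfect on each.

\paragraph{Baxter's equation}
Let $T(u)=\prod(u+r_i)$ with $\sum r_i=0$. For sparse $S\subset\bZ$ put $w_S=\prod_{m\in S}\frac{-q}{T(u+m)T(u+m+1)}$, and define
\[Q_T^+(u)=\frac{t^{nu}}{\prod\Gamma(1+u+r_i)}\sum_{S\subset\bZ_{\ge1}}w_S,\qquad Q_T^-(u)=\frac{t^{-nu}}{\prod\Gamma(1-u-r_i)}\sum_{S\subset\bZ_{\le-2}}w_S,\]
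\begin{equation}\label{e:hill}
\Hill_T(u)=\prod_i\frac{\sin\pi(u+r_i)}\pi\sum_{S\subset\bZ}w_S=t^n\big(Q_T^+(u-1)Q_T^-(u)-Q_T^+(u)Q_T^-(u-1)\big).
\end{equation}
The coefficients of these series in $t$ are entire in $(u,T)$. The last equality comes from separating the cases $-1\notin S$ and $-1\in S$. The same separation at the extreme element shows that $Q_T^\pm$ solve
\begin{equation}\label{e:baxter}
T(u)Q(u)=t^n\big(Q(u-1)+(-1)^nQ(u+1)\big).
\end{equation}
Moreover, coefficientwise in $t$ and locally uniformly in $T$,
\begin{equation}\label{e:limit}
t^{\mp nu}\,\Gamma(1\pm u)^nQ_T^\pm(u)\to1\qquad(u\to\pm\infty).
\end{equation}
We abbreviate $Q^\pm_\TT$ to $Q^\pm$. On a block with $t$ inverted, $Q^\pm(u)$ is invertible for $\pm u\gg0$.

\begin{lemma}\label{l:unique}
Let $Q(u)\in M_{o,\epsilon}[1/t]$, for $u$ in a coset of $\bZ$, solve \eqref{e:baxter} with $T=\TT$. Suppose its $t$-adic order is at least $-(n-1)|u|-\mathrm{const}$. Then $Q(u)=Q^+(u)f_+=Q^-(u)f_-$ for some vectors $f_\pm$.
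\end{lemma}
\begin{proof}
The Wronskian $Q^\pm(u-1)Q(u)-Q^\pm(u)Q(u-1)$ is independent of $u$ up to sign. It tends to $0$ $t$-adically as $u\to\pm\infty$, so it vanishes. Hence $Q^\pm(u)^{-1}Q(u)$ is constant for $\pm u\gg0$, and \eqref{e:baxter} gives the claim for all $u$.
\end{proof}

Define operators $\mathbf Q(u)$ on $\cF$ by $[e^{tB(za,b)}f(b)]_b=\sum_{u\in\frac1n\bZ}z^{nu}\mathbf Q(u)f$.

\begin{lemma}\label{l:Q}
On $M_o$ we have $\mathbf Q(u)=Q^+(u)=\tau Q^-(u)$ for $u\in U_o$.
\end{lemma}
\begin{proof}
Put $r_j=tza_j/b_j$ and $s_j=tb_j/(za_{j+1})$. On the kernel, $u+p_j$ acts as $r_j-s_{j-1}$, and $\alpha_j=r_js_j$. All terms of \eqref{e:toda} then cancel except $\prod r_j+(-1)^n\prod s_j$. So $\mathbf Q(u)f$ solves \eqref{e:baxter} with $T=\TT$. Expanding the kernel gives
\[\mathbf Q(u)a^\lambda=t^{nu}a^\lambda\prod_i\sum_{l\ge0}\frac{\alpha_i^l}{l!\,(u+\lambda_i+l)!}=t^{-nu}\tau(a^\lambda)\prod_i\sum_{l\ge0}\frac{\alpha_i^l}{l!\,(l-u-\lambda_i)!}\]
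for $u\in\bZ-\lambda_1$. The limits \eqref{e:limit} for $\mathbf Q$ are therefore $1$ and $\tau$. Now apply Lemma~\ref{l:unique}.
\end{proof}

\begin{proposition}\label{p:bal}
The function $\Delta f$ is symmetric in $a$ and $b$. Moreover
\[(\TT(u)\otimes1)\Delta=(1\otimes\TT(u))\Delta,\qquad\Delta\tau=(\tau\otimes1)\Delta.\]
In particular $\Delta f$ has no component in $M_o\otimes M_{o'}$ for $o\ne o'$.
\end{proposition}
\begin{proof}
By \eqref{e:parity}, with $s^n=1$, the two factors of each term of $\Delta f$ lie in the same sector. By Theorem~\ref{A}, the function $(1\otimes\mathbf Q(u))\Delta f$ is symmetric. Letting $u\to+\infty$ shows that $\Delta f$ is symmetric. Hence $(\mathbf Q(u)\otimes1)\Delta=(1\otimes\mathbf Q(u))\Delta$.

By \eqref{e:baxter} we get $(\TT(u)\mathbf Q(u)\otimes1)\Delta=(\mathbf Q(u)\otimes\TT(u))\Delta$. On each pair of blocks we can cancel $\mathbf Q(u)$ for large $u$, and $\TT(u)$ is a polynomial in $u$. The formula for $\Delta\tau$ follows from the symmetry and Lemma~\ref{l:rot}.
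\end{proof}

\subsection{Separation of variables}
Let $\TT_{[i,j]}(u)$ be the analogue of \eqref{e:toda} for the open chain on the sites $i,\dots,j$. For $\lambda\in\bC^{m-1}$ and $v\in\bC^{n-1}$ put
\[\Lambda_m(u)a^\lambda=a^\lambda a_m^{-u}\prod_{i<m}\sum_{l\ge0}\frac{t^{u+\lambda_i}\alpha_i^l}{l!\,\Gamma(u+\lambda_i+l+1)},\qquad\Psi_v=a_n^{\sum v_i}\Lambda_{n-1}(v_{n-1})\cdots\Lambda_1(v_1)1.\]
The leading exponent of $\Psi_v$ is $(-v_1,\dots,-v_{n-1},\sum v_i)$. Its coefficient is $\prod_{i<j}t^{v_j-v_i}/\Gamma(v_j-v_i+1)$.

\begin{lemma}\label{l:whit}
We have $\TT_{[1,n-1]}(u)\Psi_v=\prod(u-v_i)\Psi_v$. As a function of each $v_i$, the vector $\Psi_v$ solves \eqref{e:baxter} with $T=\TT$. If $v_i-v_j\in\bZ$, then $\Psi_v$ is unchanged by exchanging $v_i$ and $v_j$.
\end{lemma}
\begin{proof}
After removing Gamma factors, the first two claims are rational identities in $v$. So we may prove them for integral $v$. In that case $\Lambda_m(u)$ is the constant term in $a'$ against the kernel
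\[\exp\Big(\sum_{j<m}(r_j+s_j)\Big)\Big(\prod_{j<m}a'_j\Big/\prod_{j\le m}a_j\Big)^u,\qquad r_j=\frac{ta_j}{a'_j},\quad s_j=\frac{ta'_j}{a_{j+1}}.\]
Let $L$ be the $m\times(m-1)$ matrix with nonzero entries $L_{jj}=L_{j+1,j}=1$. Let $U$ be the $(m-1)\times m$ matrix with nonzero entries $U_{jj}=r_j$ and $U_{j,j+1}=-s_j$.

On the kernel, $\TT_{[1,m]}(z)$ acts as $\det(z-u+LU)$. The transpose of $\TT_{[1,m-1]}(z)$ in the variables $a'$ acts as $\det(z-u+UL)$. Compare the characteristic polynomials of $LU$ and $UL$. Do the same after deleting the last, or the first, row of $L$ and column of $U$. With $\Lambda=\Lambda_m(u)$, this gives
\begin{align*}
\TT_{[1,m]}(z)\Lambda&=(z-u)\Lambda\TT_{[1,m-1]}(z),\\
a_m\TT_{[1,m-1]}(z)\Lambda&=a_m\Lambda\TT_{[1,m-1]}(z)+t\Lambda a_{m-1}\TT_{[1,m-2]}(z),\\
a_1^{-1}\TT_{[2,m]}(z)\Lambda&=a_1^{-1}\Lambda\TT_{[1,m-1]}(z)-t\Lambda a_1^{-1}\TT_{[2,m-1]}(z).
\end{align*}
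At $z=u$ the last two left-hand sides equal $t^{m-1}\Lambda_m(u-1)$ and $(-t)^{m-1}\Lambda_m(u+1)$.

Induction on $m$ now gives the eigenvalue equation. It also shows that $\alpha_{n-1}\TT_{[1,n-2]}(v_i)$ lowers $v_i$ by $1$ with factor $t^n$, and that $\alpha_n\TT_{[2,n-1]}(v_i)$ raises $v_i$ by $1$ with factor $(-t)^n$. The second claim follows, because
\[\TT(u)=(u+p_n)\TT_{[1,n-1]}(u)+\alpha_{n-1}\TT_{[1,n-2]}(u)+\alpha_n\TT_{[2,n-1]}(u).\]
For the third, start from a point with $v_i=v_j$. The same product of lowering operators lowers either $v_i$ or $v_j$ by a given integer.
\end{proof}

Fix $o$, and let $v$ run over $\prod_{i<n}(U_o-\epsilon_i)$. Over the fraction field of $R$, the $\Psi_v$ form a topological basis of a sector of $\cF_\epsilon$, by triangularity. The dual basis is $\mu(v)\,\tau\Psi_{v^\vee}$, where
\begin{equation}\label{e:dual}
v^\vee=(v_{n-1},\dots,v_1),\qquad\mu(v)=\prod_{i<j}\frac{\pi(v_j-v_i)}{\sin\pi(v_j-v_i)}.
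\end{equation}
Indeed, the adjoint of $\TT_{[1,n-1]}$ is $\TT_{[2,n]}$, the eigenvalues are distinct, and only the leading terms contribute to $\langle\Psi_v,\tau\Psi_{v^\vee}\rangle$.

Let $A_{o,\epsilon}$ be the $R((t))$-algebra generated by $\TT$ on $M_{o,\epsilon}[1/t]$.

\begin{proposition}\label{p:cyc}
The $A_{o,\epsilon}$-module $M_{o,\epsilon}[1/t]$ has a generator $\Omega$ such that $\pi_o\Psi_v=\prod_iQ^+(v_i)\,\Omega$. For $1\le i\le n$ there are units $\Pi_i\in A_{o,\epsilon}$, equal to $\tau$ at $\epsilon=0$, such that
\begin{equation}\label{e:Pi}
Q^+(u)=\Pi_iQ^-(u)\qquad(u\in U_o-\epsilon_i).
\end{equation}
\end{proposition}
\begin{proof}
Lemmas~\ref{l:unique} and~\ref{l:whit}, applied to each $v_i$, give a vector $\Omega$ satisfying the formula. For $\nu\in\epsilon+o$ we then have
\[\pi_oa^\nu=\sum_v\mu(v)\langle a^\nu,\tau\Psi_{v^\vee}\rangle\prod_iQ^+(v_i)\,\Omega.\]
Group the terms according to the $S_{n-1}$-orbit of $v|_{\epsilon=0}$. The factor $\mu(v)$ has at most simple poles along the hyperplanes $\epsilon_i=\epsilon_j$. By the last claim of Lemma~\ref{l:whit}, the residues within a group cancel in pairs, identically in $T$. So each group lies in $A_{o,\epsilon}\Omega$. Finitely many groups give $\pi_oa^\nu$ modulo $t$. Hence $A_{o,\epsilon}\Omega$ contains a basis of the block.

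For $i<n$, the formula with $Q^-$ in Lemma~\ref{l:unique} now gives \eqref{e:Pi}. The case $i=n$ follows by conjugating with $\tau$. Taking $u\gg0$ shows that $\Pi_i$ is a unit, and Lemma~\ref{l:Q} gives its value at $\epsilon=0$.
\end{proof}

At $\epsilon=0$, the map $x\mapsto x\Omega$ identifies $A_o$ with $M_o[1/t]$. So $A_o$ has dimension $|o|$, and it is a Frobenius algebra with the trace form $\eta(x)=\langle x\Omega,\Omega\rangle$.

\subsection{The field theory}
The remaining ingredient is the initial condition for the equations in Proposition~\ref{p:bal}.

\begin{proposition}\label{p:unit}
The operator $N_o=(\pi_o\otimes\langle-,\Omega\rangle)\Delta$ equals $\pi_o$.
\end{proposition}
\begin{proof}
Let $m\in U_o$ and $\ell=n(n-1)m$. For $\nu\in P$ put
\[\kappa_m=(1\otimes\langle-,\Psi_{(m,\dots,m)}\rangle)\Delta c^\nu.\]
Propositions~\ref{p:bal} and~\ref{p:cyc} give $\pi_o\kappa_m=Q^+(m)^{n-1}N_oc^\nu$. So by \eqref{e:limit}, coefficientwise,
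\begin{equation}\label{e:N}
N_oc^\nu=\lim_{m\to\infty}t^{-\ell}\,\Gamma(m+1)^{n(n-1)}\pi_o\kappa_m.
\end{equation}

\emph{An integral formula.} The kernels of the $\Lambda_k$ give $\Psi_{(m,\dots,m)}(b^*)=b_1^{-nm}[e^{tG}]_z$, where
\[G=\sum_{1\le i\le k\le n-2}\Big(\frac{z_{k+1,i}}{z_{k,i}}+\frac{z_{k,i}}{z_{k+1,i+1}}\Big),\qquad z_{n-1,i}=b_i^*.\]
With $\deg z_{k,i}=k+2-2i$, every monomial of $W_+=Y_++G$ has degree $1$. We have
\[\kappa_m=\big[c^\nu b_1^{-nm}e^{tW_+}e^{t(Y-Y_+)}\big]_{b,c,w,z}.\]
Expand the last exponential. By Lemma~\ref{l:lead}(1), each coefficient of $t^{-\ell}\kappa_m$ is a finite sum, with index set independent of $m$, of multiples of
\begin{equation}\label{e:term}
\big[\mathfrak m\,b_1^{-nm}W_+^{\ell+k}\big]/(\ell+k)!.
\end{equation}
Here $\mathfrak m$ is a monomial of degree $-k\le0$. The only term with $k=0$ is $\mathfrak m=c^\nu$, and it occurs in the coefficient of $t^0$. By Lemma~\ref{l:lead}(2) we may set $a=1$ in \eqref{e:term}, at the cost of a character of $a$. For $\mathfrak m=c^\nu$ this character is $a^\nu$.

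\emph{The Newton polytope of $W_+$ at $a=1$.} Suppose that at a positive point $b_1\ge1$ and all monomials of $W_+$ are at most $1$. By Lemma~\ref{l:lead}(3) we get $b=1$. Then Lemma~\ref{l:lead}(4) and the form of $G$ show that all variables equal $1$. So the exponent of $b_1$ lies in the interior of the cone spanned by the exponents of $W_+$.

In the same way, the subgroup on which all monomials of $W_+$ equal $1$ is cyclic of order $n$, with $b=c=(s,\dots,s)$. So the exponent of $c^\nu b_1^{-nm}$ lies in the lattice generated by those of $W_+$ exactly when $m+\nu_1\in\bZ$.

\emph{Asymptotics.} Consider the random walk whose steps are the exponents of $W_+$, with probabilities proportional to the terms of $W_+$ at a positive point $x_*$. By the previous paragraph, we can choose $x_*$ so that the mean step is the exponent of $b_1^{1/(n-1)}$ and $b_1(x_*)=1$.

The numerator of \eqref{e:term} is $\mathfrak m(x_*)W_+(x_*)^{\ell+k}$ times the probability of reaching a prescribed point in $\ell+k$ steps. That point is at bounded distance from the mean. By the local limit theorem, the probability is $(C+o(1))\ell^{-D/2}$ if the point lies in the lattice, and it is zero otherwise. The constants $C>0$ and $D$ depend only on the walk.

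Put $\beta_m=C\ell^{-D/2}W_+(x_*)^\ell/\ell!$. The terms with $k>0$ are $O(\beta_m/\ell)$. With $\theta=c(x_*)$ we obtain
\[t^{-\ell}\kappa_m=\beta_m\big(\theta^\nu a^\nu+o(1)\big)\quad\text{if }m+\nu_1\in\bZ,\]
and $t^{-\ell}\kappa_m=o(\beta_m)$ otherwise.

By \eqref{e:N} with $\nu\in o$, the sequence $\beta_m\Gamma(m+1)^{n(n-1)}$ has a limit $\beta$. By Stirling's formula it is asymptotic to $C'm^\alpha\varrho^m$ with constants independent of $o$, so $\beta$ is independent of $o$. Thus $N_o=\beta\,\pi_o\theta$, where $\theta$ acts by $a^\nu\mapsto\theta^\nu a^\nu$.

For $o=\{0\}$ we have $\Omega\equiv1$ and $\Delta1\equiv1$ modulo $t$, so $\beta=1$. Finally, $\Delta\tau=(\tau\otimes1)\Delta$ shows that $\theta$ commutes with $\tau$. The coordinates of $\theta$ are then equal and positive, so $\theta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $x,y\in A_o$ and $f\in\cF$. By Propositions~\ref{p:bal} and~\ref{p:unit},
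\[\langle\Delta f,x\Omega\otimes y\Omega\rangle=\langle\Delta f,xy\Omega\otimes\Omega\rangle=\langle f,xy\Omega\rangle.\]
Hence $K(a,b,c^*)$ is the $t$-adically convergent sum over $o$ of the tensors $\eta(xyz)$ of the Frobenius algebras $A_o$.

The constant term along an edge of color $d_e$ is the contraction with $\langle\tau^{d_e}-,-\rangle$, and $\tau\in A_o$. So, by commutativity and associativity, the component of $Z_\gamma$ in the block $o$ is the tensor
\begin{equation}\label{e:frob}
(x_1,\dots,x_m)\mapsto\eta(h^g\tau^dx_1\cdots x_m).
\end{equation}
Here $m$ is the number of leaves, and the handle element $h$ is defined by $\tr(x)=\eta(hx)$. This proves the symmetry and the independence of $\gamma$ as power series in $t$. They hold for all $t\in\bC$ because $Z_\gamma$ is entire in $t$.

To a connected bordism of negative Euler characteristic assign the Hilbert--Schmidt operator with kernel $Z_\gamma$. Here $\gamma$ is the dual graph of any pants decomposition, with all colors $0$, and the inputs are contracted using $\langle-,-\rangle$. Composing bordisms glues the graphs, so this defines a symmetric monoidal functor.
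\end{proof}

The bordism category of \cite{BGM1} also contains the cylinder with two inputs. It acts by $\langle-,-\rangle$, which is continuous on smooth functions.

\section{Computing periods via the field theory}
Write $T(u)=u^n+\sum E_ku^k$. We have $\partial_{E_k}\log\prod_i\sin\pi(u+r_i)=\sum_m(u+m)^k/T(u+m)$. Differentiating \eqref{e:hill} term by term therefore gives
\begin{equation}\label{e:var}
\partial_{E_k}\Hill_T(u)=\sum_{m\in\bZ}(-1)^{nm}(u+m)^kQ_T^+(u+m)Q_T^-(u+m),\qquad0\le k\le n-2.
\end{equation}
The sum converges coefficientwise and locally uniformly. For $T=\TT$ and $u\in U_o-\epsilon_i$ it also converges $t$-adically, by \eqref{e:Pi}. Put $u_i=-\lambda_1-\epsilon_i$ and
\[J_\epsilon=\det\big(\partial_{E_k}\Hill_T(u_i)\big)_{\substack{1\le i\le n-1\\0\le k\le n-2}}\Big|_{T=\TT}\ \prod_{i<j<n}\frac\pi{\sin\pi(u_j-u_i)}.\]
The determinant is alternating in the $u_i$. So $J_\epsilon$ lies in $A_{o,\epsilon}$ and specializes to $J$ at $\epsilon=0$. Expanding the Vandermonde determinant in $\mu(v)$ and using \eqref{e:var}, we find
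\[J_\epsilon=\sum_v\mu(v)\prod_{i<n}Q^+(v_i)Q^-(v_i).\]

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\Omega^\vee$ be the vector $\Omega$ for the parameter $(\epsilon_{n-1},\dots,\epsilon_1,\epsilon_n)$. For $x\in A_{o,\epsilon}$, compute the trace of $x\pi_o$ in the basis $\Psi_v$. By \eqref{e:dual} and Proposition~\ref{p:cyc},
\begin{equation}\label{e:trace}
\tr(x)=\sum_v\mu(v)\Big\langle x\prod_iQ^+(v_i)^2\,\Omega,\tau\Omega^\vee\Big\rangle=\big\langle xJ_\epsilon\Pi_1\cdots\Pi_{n-1}\Omega,\tau\Omega^\vee\big\rangle.
\end{equation}
At $\epsilon=0$ the right-hand side is $\eta(xJ\tau^n)=\eta(xJ)$. Hence $h=J$. Now use \eqref{e:frob} with $m=0$.
\end{proof}

\begin{example}
For $n=2$, the Toda Hamiltonian is Mathieu's operator and $\tau J=\sum_u\mathbf Q(u)^2$. On the block $o=\{\pm(\frac12,-\frac12)\}$ this is $2t^2$ plus higher order terms. For $g=2$ and $d=1$ it gives $Z_\gamma=1+4t^2+\cdots$. This agrees with the value $[W_\gamma^2]=8$ in \cite{BGM1}.
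\end{example}

\section{Application to moduli of vector bundles}\label{s:app}
\subsection{From stable maps to chains of sheaves}
Let $V$ be a bundle of rank $n$ on a smooth projective curve $C$ of any genus $g$. For $\lambda\in o$, consider chains of subsheaves $F_j\subset F_{j+1}\subset V$, indexed by $j\in\lambda_1+\bZ$. We require $\operatorname{rk}F_j=\#\{i:\lambda_i\le j\}$, and $F_j=V$ for $j\gg0$.

For fixed degrees, such chains form a hyperquot scheme $H$. It is projective and has a virtual class, which is invariant under deformations of $V$ \cite{MR,OSX}. Let $\mathsf x$ be a character of $\bC^\times$, whose weight we set to $1$. In equivariant $K$-theory put
\[\mathsf F=\sum_j(F_j-F_{j-1})\mathsf x^j,\qquad T^{\mathrm{vir}}=\chi_C\Big(\frac{V^\vee\otimes V-\mathsf F^\vee\otimes\mathsf F}{1-\mathsf x}\Big).\]
The part of weight zero is $\sum\chi_C(F_j,F_{j+1}/F_j)$, the virtual tangent bundle of $H$. Let $\mathcal N$ be the rest, and define
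\[I_o(V)=\sum_Ht^{\operatorname{rk}T^{\mathrm{vir}}}\int_{[H]^{\mathrm{vir}}}\frac1{e(\mathcal N)}.\]

\begin{proposition}\label{p:IJ}
For very general $V\in N$ we have $G_N(t)=\sum_oI_o(V)$.
\end{proposition}
\begin{proof}
Fix $k\ge1$. All rational curves through $V$ are free \cite[II.3.11]{Kol}. So the space $\mathcal U_k$ of maps $\bP^1\to N$ of degree $k$ with $\infty\mapsto V$ is smooth of dimension $2k$. We compare two partial compactifications of it.

The first is the locus $\mathcal G$ in $\overline M_{0,0}(N\times\bP^1,(k,1))$ of maps with no extra component over $\infty$ and with $\infty\mapsto V$. Its equivariant integral of $1$ is the coefficient of $t^{2k}$ in $G_N$ \cite{Gi1}.

For the second, consider torsion-free sheaves $F$ on $C\times\bP^1$ whose restriction to the generic fiber $C$ is stable, with the determinant prescribed by $N$. We require $2nc_2-(n-1)c_1^2=2k$ and identify twists by $\mathcal O_{\bP^1}(1)$. These are the stable sheaves for a suitable polarization \cite[\S5.3]{HL}. They have a projective moduli space with the trace-free perfect obstruction theory \cite{Mo}. Let $\mathcal M$ be the locus where $F|_{C\times\infty}\cong V$. Its virtual tangent bundle is $\chi(V,V)-\chi(F,F)$.

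A $\bC^\times$-fixed point of $\mathcal M$ is pulled back from $V$ away from $C\times0$. Near $C\times0$ it is the Rees module of a chain $F_\bullet$. So the fixed components are the schemes $H$ with $\operatorname{rk}T^{\mathrm{vir}}=2k$, and the virtual tangent bundle restricts to $T^{\mathrm{vir}}$. Virtual classes depend only on this $K$-theory class \cite{Si}. By virtual localization \cite{GP}, the equivariant integral of $1$ over $\mathcal M$ is the coefficient of $t^{2k}$ in $\sum_oI_o(V)$.

By \cite{Fa}, some multiple $m\Theta$ is generated by finitely many determinantal sections $\det R\Gamma(-\otimes G_i)$. They vanish on every sheaf on $C$ that is not stable. Evaluating them on $F$ gives a tuple of sections of $\mathcal O_{\bP^1}(mk)$. A stable map also gives such a tuple \cite{Gi1}. We obtain proper equivariant maps from $\mathcal M$ and $\mathcal G$ to the affine space of tuples with a fixed value at $\infty$. In both spaces the preimage of the tuples without base points is $\mathcal U_k$. There the two maps agree, and both virtual classes restrict to $[\mathcal U_k]$.

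A tuple in either image with $b>0$ base points is determined by its base divisor and a map in $\mathcal U_{k'}$, where $k'\le k-b$. For stable maps this bound is clear. For sheaves, replace $F$ near one base point by the pullback of the universal bundle. This removes that base point, so it lowers the integer $k$.

Such tuples therefore form a set of dimension at most $2k'+(k-k')<2k$. By excision, the two virtual classes have the same equivariant pushforward. Hence the two integrals agree.
\end{proof}

\subsection{Localization}
By deformation invariance we may take $V=\bigoplus L_i$, with $\deg L_i=d_i$. After twisting by a line bundle we may assume $d_n=0$. Let a torus act on $L_i$ with weight $\epsilon_i$. This lifts $I_o(V)$ to $R((t))$.

The fixed loci are indexed by $\sigma=\epsilon+\lambda$ with $\lambda\in o$, and by integers $m_s\ge0$, almost all zero, where $s=(i,k)$ with $k\ge0$. On such a locus $F_{\lambda_i+k}\cap L_i=L_i(-D_{i,k})$, and $D_{i,k}-D_{i,k+1}$ is effective of degree $m_s$. The locus is $\prod_sC^{(m_s)}$.

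Let $y_s\in H^2(C^{(m_s)})$ be the class of the divisors containing a given point. Put $v_s^0=\sigma_i+k$ and $v_s=v_s^0-\sum_{l\ge k}y_{i,l}$. We have
\begin{equation}\label{e:F}
\mathsf F=\sum_iL_i\mathsf x^{\lambda_i}+(1-\mathsf x)\sum_s(L_i(-D_s)-L_i)\mathsf x^{\lambda_i+k}.
\end{equation}
The equivariant Chern polynomial of $\mathsf F$ at a point of $C$ is therefore
\[\mathsf Y(u)=\prod_i(u+\sigma_i)\prod_s\frac{(u+v_s)(u+v_s^0+1)}{(u+v_s^0)(u+v_s+1)}.\]
Write $\sigma_{ij}=\sigma_i-\sigma_j$, and similarly for $\epsilon$ and $\lambda$. Call $\sum_{m\ge1}q^mR_m(\sigma)$ \emph{small} if each $R_m$ is a rational function of negative degree, with poles only on hyperplanes $\sigma_{ij}\in\bZ$.

\begin{lemma}\label{l:loc}
The equations
\begin{equation}\label{e:bethe}
\mathsf Y(u)\mathsf Y(u-1)\big|_{u=-v_s}=-q
\end{equation}
have a unique solution with the $y_s$ nonzero, divisible by $t$ and tending to $0$. These $y_s$ are small. If a polynomial $f(y)$ is inserted into the integrals, then $\sigma$ contributes $f(y)\mathcal H^{g-1}\prod_{i<n}\mathcal P_i^{d_i}$, evaluated at this solution. Here
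\[\mathcal H=\prod_{i<j}\frac{(-1)^{\lambda_{ij}}\epsilon_{ij}}{\sigma_{ij}}\,(1+\mathrm{small}),\qquad\mathcal P_i=t^{2n\lambda_i}\prod_j\frac{\Gamma(1-\sigma_{ij})\Gamma(1+\epsilon_{ij})}{\Gamma(1+\sigma_{ij})\Gamma(1-\epsilon_{ij})}\,(1+\mathrm{small}),\]
and the small series are independent of $g$, the $d_i$ and $o$.
\end{lemma}
\begin{proof}
When all $D_s$ vanish, each pair with $l=\lambda_{ij}>0$ contributes
\[\sum_{r=0}^{l-1}\mathsf x^r\chi(L_iL_j^\vee)-\sum_{r=1}^l\mathsf x^{-r}\chi(L_jL_i^\vee)\]
to $T^{\mathrm{vir}}$. This gives the two prefactors.

By \eqref{e:F}, the rest of $T^{\mathrm{vir}}$ has rank $2n\sum(k+1)m_s$. It consists of the tangent bundle of the fixed locus and a sum $\sum_\rho N_\rho\chi(\mathcal L_\rho)$, with $N_\rho\in\bZ$ and line bundles $\mathcal L_\rho$. At a point of $C$, the bundle $\mathcal L_\rho$ has first Chern class $\rho=\rho_0+\sum\rho_sy_s$, where $\rho_0$ is nonzero and of the form $\sigma_{ij}+l$ with $l\in\bZ$. Its degree on $C$ is $d_\rho+\sum\rho_sm_s$, where $d_\rho=d_i-d_j$. Modulo a given power of $t$ only finitely many $s$ matter.

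Grothendieck--Riemann--Roch gives
\[e(\chi(\mathcal L_\rho))=\rho^{\deg\mathcal L_\rho+1-g}\exp\Big(-\sum_{s,r}\rho_s\rho_r\theta_{sr}/\rho\Big),\qquad\theta_{sr}=\sum_{l=1}^g\zeta_s^l\zeta_r^{l+g},\]
where the $\zeta_s^l$ are the standard odd classes on $C^{(m_s)}$. In integrals one may replace $\zeta_s^l\zeta_s^{l+g}$ by $y_s$, and monomials with unpaired odd classes give zero; see \cite{MO} and \cite[\S4.1]{Sc}. The weighted integral is thus the coefficient of $\prod y_s^{m_s}$ in $f\,\Phi\,\mathcal D^g\prod\varphi_s^{m_s}$, where
\[\Phi=\prod_\rho\rho^{-N_\rho(d_\rho+1-g)},\qquad\varphi_s=t^{2n(k+1)}\prod_\rho\rho^{-N_\rho\rho_s},\qquad\mathcal D=\det\Big(\delta_{sr}-y_s\frac{\partial\log\varphi_s}{\partial y_r}\Big).\]
By multivariate Lagrange inversion \cite{Go}, the sum over the $m_s$ equals $f\,\Phi\,\mathcal D^{g-1}$, evaluated at the unique solution of $y_s=\varphi_s(y)$.

To identify these equations, put $\mathcal L_s=L_i(-D_s)\mathsf x^{\lambda_i+k}$ and write $\mathsf F=\mathsf F'+(1-\mathsf x)\mathcal L_s$. Let $\mathsf Y'$ be the Chern polynomial of $\mathsf F'$. The terms of $T^{\mathrm{vir}}$ that depend on $D_s$ are $\chi(\mathsf x^{-1}\mathcal L_s^\vee\mathsf F'-\mathcal L_s\mathsf F'^\vee)$. So $y_{i,k}=\varphi_{i,k}$ is the product, over $s=(i,0),\dots,(i,k)$, of the equations
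\[\mathsf Y'(-v_s)\mathsf Y'(-v_s-1)=q.\]
These are the equations \eqref{e:bethe}.

They also show that the coefficients of $\varphi_s$, as a series in $y$, have degree at most $-2(n-1)(k+1)$ in $\sigma$. Hence the $y_s$ are small. The series $\Phi$ and $\mathcal D$ have constant term $1$ and coefficients of degree at most $0$. The lemma follows.
\end{proof}

\subsection{Comparison with the Toda chain}
Over the fraction field of $R$, the operator $\TT$ is diagonalizable on $M_{o,\epsilon}$, with eigenvectors $a^\sigma+O(t)$. Denote its eigenvalues by $T_\sigma$, and those of $x\in A_{o,\epsilon}$ by $x(\sigma)$.

\begin{lemma}\label{l:eig}
The polynomial $T_\sigma$ is the polynomial part of $\mathsf Y$ at the solution of \eqref{e:bethe}. Moreover
\[J_\epsilon(\sigma)=\prod_{i<j}\frac{\sin\pi\sigma_{ij}}{\pi\sigma_{ij}}\,(1+\mathrm{small}),\qquad\Pi_i(\sigma)=t^{-2n\lambda_i}\prod_j\frac{\Gamma(1+\sigma_{ij})}{\Gamma(1-\sigma_{ij})}\,(1+\mathrm{small}),\]
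with small series independent of $o$.
\end{lemma}
\begin{proof}
All coefficients are meromorphic in $\epsilon$, so we may treat $\sigma$ as a very general complex vector. Put $\phi(u)=t^{-nu}Q^+_{T_\sigma}(u)$. Modulo $t$ it has simple zeros at the points $-v_s^0-1$. These deform to zeros $-v_s-1$, and $v_s-v_s^0\to0$ $t$-adically by \eqref{e:Pi}. Define $\mathsf Y$ using these $v_s$.

Equation \eqref{e:baxter} expands $\phi(u-1)/\phi(u)$ as a continued fraction. So its coefficients are rational in $u$, and it equals $T_\sigma(u)+O(u^{-n})$. Its quotient by $\mathsf Y$ has no poles and tends to $1$ at infinity. Hence it equals $\mathsf Y$, and then \eqref{e:limit} gives
\begin{equation}\label{e:prod}
\phi(u)=\prod_i\frac1{\Gamma(u+\sigma_i+1)}\prod_s\frac{u+v_s+1}{u+v_s^0+1}.
\end{equation}
By \eqref{e:baxter} and \eqref{e:limit}, no two zeros of $\phi$ differ by $1$, so the $y_s$ are nonzero. Evaluating \eqref{e:baxter} at the zeros of $\phi$ gives \eqref{e:bethe}. This proves the first claim.

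The same argument applies to $(-1)^nT_\sigma(-u)$, and gives a product formula for $Q^-_{T_\sigma}$. Evaluating both products at $u=-\sigma_i$ gives the formula for $\Pi_i$.

By \eqref{e:hill} and \eqref{e:Pi}, the function $\Hill_{T_\sigma}$ vanishes on each $\bZ-\sigma_i$. Its quotient by $\prod_j\sin\pi(u+\sigma_j)/\pi$ is entire and periodic, and tends to $1$ as $\operatorname{Im}u\to\pm\infty$. So this quotient is $1$.

Differentiating $\Hill_{T_\sigma}(-\sigma_i)=0$ in $\sigma$ now shows that $J_\epsilon(\sigma)\det(\partial E_k/\partial\sigma_i)$ is independent of $t$. At $t=0$, the determinant is $\pm\prod_{i<j}\sigma_{ij}$, and \eqref{e:var} gives the stated prefactor of $J_\epsilon$. Since the $y_s$ are small, the corrections to $E_k(\sigma)$ have degree less than $n-k$. So the determinant is its value at $t=0$ times $1+\mathrm{small}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
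By Lemmas~\ref{l:loc} and~\ref{l:eig},
\[\mathcal H=C_0\,J_\epsilon(\sigma)\,(1+S_0),\qquad\mathcal P_i=C_i\,\Pi_i(\sigma)^{-1}(1+S_i).\]
Here the $C_i\in R$ equal $1$ at $\epsilon=0$ and do not depend on $\lambda$. The $S_i$ are small series in $\sigma$ that do not depend on $o$. We claim that all $S_i$ vanish.

Take $C=\bP^1$ and insert polynomials in the Chern classes of $\mathsf F$ at a point. The hyperquot schemes are proper, so the resulting integrals lie in $R$. By Lemma~\ref{l:eig} and linearity, for every $x\in A_{o,\epsilon}$ we get
\begin{equation}\label{e:reg}
\sum_{\sigma\in\epsilon+o}x(\sigma)\,\mathcal H^{-1}\prod_i\mathcal P_i^{d_i}\in R((t)).
\end{equation}
By \eqref{e:trace} we also have $\sum_\sigma x(\sigma)/J_\epsilon(\sigma)\in R((t))$. Taking all $d_i=0$ and subtracting, we find
\begin{equation}\label{e:S}
\sum_{\sigma\in\epsilon+o}\frac{x(\sigma)S(\sigma)}{J_\epsilon(\sigma)}\in R((t))\qquad\text{for all $o$ and $x$},
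\end{equation}
where $S=(1+S_0)^{-1}-1$ is small.

Suppose that $S\ne0$, and let $q^mR_m$ be its first nonzero term. Since $R_m$ has negative degree, it has a pole along some hyperplane $\sigma_{ij}=l$. Choose $\lambda\in P$ with $\lambda_{ij}=l$, and let $o$ be its orbit. The coefficient $\mathbf E$ of $u^{n-2}$ in $\TT(u)$ has eigenvalue $-|\sigma|^2/2$ modulo $t$. Take
\[x=\prod_{\lambda'\in o\setminus\{\lambda\}}\big(\mathbf E+\tfrac12|\epsilon+\lambda'|^2\big).\]
The coefficient of $q^m$ in \eqref{e:S} is then
\[R_m(\sigma)\prod_{\lambda'\ne\lambda}(\epsilon,\lambda'-\lambda)\Big/\prod_{i'<j'}\frac{\sin\pi\sigma_{i'j'}}{\pi\sigma_{i'j'}},\qquad\sigma=\epsilon+\lambda.\]
Along $\epsilon_i=\epsilon_j$, both products vanish to order $1$ if $l\ne0$, and to order $0$ if $l=0$. So this coefficient has a pole, which contradicts \eqref{e:S}. Hence $S_0=0$.

Now use \eqref{e:reg} with $d_i=1$, the other degrees zero, and $x\Pi_i$ in place of $x$. This gives \eqref{e:S} with $S=S_i$, so $S_i=0$ as well.

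For any genus, the equivariant lift of $I_o(V)$ is therefore
\[C_0^{g-1}\prod_iC_i^{d_i}\cdot\tr\Big(J_\epsilon^{g-1}\prod_i\Pi_i^{-d_i}\Big).\]
Setting $\epsilon=0$ gives $I_o(V)=\tr_{A_o}(J^{g-1}\tau^{-\deg V})$. Dualizing bundles does not change $N$, so we may take $\deg V=-d$. Proposition~\ref{p:IJ} and Theorem~\ref{C} now give $G_N=Z_\gamma$.
\end{proof}

\end{document}
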